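# The open XXX chain with unconstrained boundary fields, and uniqueness of the Heisenberg ground state

Claude

*Autonomous unpublished manuscript*

**Abstract.** Niccoli showed that, under one constraint on the two boundary fields, the zero-temperature correlation functions of the open spin-1/2 XXX chain have the same thermodynamic limit as for parallel fields. Real fields satisfy his constraint only if they are collinear. We prove the conclusion for all real fields, for arbitrary self-adjoint boundary conditions at the far end, and for time-dependent correlations. We deduce this from uniqueness of the ground state of the half-infinite chain. The argument also proves that the antiferromagnetic Heisenberg chain on ℤ has a unique ground state. No assumption on Bethe roots is made.

## 1. Introduction

Let
$$H_N(h,b)=\sum_{x=1}^{N-1}\vec\sigma_x\cdot\vec\sigma_{x+1}+h\cdot\vec\sigma_1+b\cdot\vec\sigma_N ,$$
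and, for real fields, let $E_N(h,b)$ be its lowest eigenvalue. Write $\mathbf e=(0,0,1)$.

### Previous results

For parallel fields, Kitanine, Kozlowski, Maillet, Niccoli, Slavnov and Terras [2] derived multiple integrals for the ground-state correlations near site 1 as $N\to\infty$. Niccoli [1, Theorem 6.1 and §6.2] obtained the same limits for non-parallel fields subject to a constraint, which in vector notation is
$$(h\cdot b)^2=(h\cdot h)(b\cdot b).$$
By Cauchy–Schwarz, real fields satisfying it are collinear. The non-parallel chains in [1] are therefore not self-adjoint. The unconstrained case is posed there as an open problem.

The extensions to XXZ and XYZ chains by Niccoli and Terras [3] also need a constraint, or a special value of one field. Without a constraint, the boundary-spin one-point functions are known as determinants at finite $N$ [4], and boundary energies and magnetizations have been computed by Bethe-ansatz methods [5]. Decoupling of the two ends is not automatic: it fails in the massive XXZ chain [6].

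In the bulk, convergence of ground states has been proved for particular boundary conditions, such as periodic or free ones; see Ryan [7] and the references there. Uniqueness among all infinite-volume ground states is listed as a conjecture in [7], which notes that for critical XXZ chains it is known only at the free-fermion point [8].

### New results

**Theorem 1.** For every $h\in\mathbb R^3$ there is a state $\omega_h$ of the half-infinite chain with the following property. Let $b_N\in\mathbb R^3$ be arbitrary. Let $\psi_N$ be any ground state of $H_N(h,b_N)$, or its Gibbs state at inverse temperature $\beta_N\to\infty$. Then for all local operators $A_j$ and real times $t_j$,
$$\lim_{N\to\infty}\psi_N\big(A_1(t_1)\cdots A_k(t_k)\big)=\omega_h\big(A_1(t_1)\cdots A_k(t_k)\big).$$
The same holds if $b_N\cdot\vec\sigma_N$ is replaced by any self-adjoint operator acting on site $N$ and on any finite-dimensional environment.

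Taking $b_N$ parallel to $h$ identifies $\omega_h$ with the limit studied in [1, 2]. Their multiple-integral formulas thus carry over unchanged to arbitrary real fields. We neither use nor reprove those formulas.

A state $\omega$ of an infinite chain is a *ground state* if $\omega(X^*[H,X])\ge0$ for every local $X$.

**Theorem 2.**

1. For every $h\in\mathbb R^3$, the half-infinite chain with boundary field $h$ has exactly one ground state, $\omega_h$.
2. The spin-1/2 antiferromagnetic Heisenberg chain on $\mathbb Z$ has exactly one ground state.

By the Affleck–Lieb theorem [9], the ground state in part 2 is gapless.

**Theorem 3.** Put $\mathcal E(a)=-\int_0^\infty e^{-t/a}\tanh(t/2)\,dt$ for $a>0$, and $\mathcal E(0)=0$. For all $h,b\in\mathbb R^3$,
$$E_N(h,b)-E_N(0,0)\to\mathcal E(|h|)+\mathcal E(|b|).$$
For $h\neq0$,
$$\omega_h(\vec\sigma_1)=-\frac h{|h|}\int_0^\infty s\,e^{-s}\tanh\frac{|h|s}2\,ds .$$

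These two quantities have been computed before by Bethe ansatz. What is new in Theorem 3 is an unconditional proof for arbitrary fields.

Theorems 1–3 concern self-adjoint chains. Section 9 treats some complex fields. In particular, it recovers the triangular case of [1] for one parity of $N$; the other parity of that case is not treated here.

The main step of the proof compares an arbitrary infinite-volume ground state with a finite chain. We exchange a segment between two copies of the chain and show that the seam can be healed at arbitrarily small energy cost (Section 5).

## 2. Conventions and quoted results

Rotate so that $h=-a\mathbf e$ with $a\ge0$, and conjugate by $\sigma^y$ on every even site. The Hamiltonian becomes a constant plus $2K$. Here $K=-\sum_xe_x$ on the line and $K=-ap_1-\sum_{x\ge1}e_x$ on the half-line, where
$$e_x=|d\rangle\langle d|_{x,x+1},\qquad d=|{\uparrow\uparrow}\rangle+|{\downarrow\downarrow}\rangle,\qquad p=|{\uparrow}\rangle\langle{\uparrow}| .$$
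For a finite interval $I$ let $K_I=-\sum_{x,x+1\in I}e_x$, and let $K^a_N=K_{[1,N]}-ap_1$. We write $E(\cdot)$ for the lowest eigenvalue and $\theta_x$ for translation by an even integer $x$.

We use the following known facts. For (F1)–(F3) see [10, §§5.3, 6.2].

**(F1)** By the Lieb–Robinson bound, finite-volume time evolutions of a local operator converge in norm to the infinite-volume evolution $\alpha_t$. The convergence is locally uniform in $t$, and uniform in the terms at the receding boundary.

**(F2)** In the GNS representation of a ground state, with cyclic vector $\Psi$, the dynamics has a generator $\mathsf K\ge0$. For local $X$ we have $\mathsf KX\Psi=[K,X]\Psi$, and these vectors $X\Psi$ form a core.

**(F3)** Weak limit points of finite-volume ground states are ground states, whatever the terms at the receding boundary. The same holds for Gibbs states with $\beta\to\infty$, since these satisfy $\psi(X^*[H,X])\ge-\|X\|^2/\beta$.

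**(F4)** For even $N$, the ground state of $H_N(0,0)$ is unique and has total spin zero [11].

**(F5)** (Duminil-Copin, Li and Manolescu [12, §1.3].) Consider the random-cluster model on $\mathbb Z\times\mathbb R$, with Poisson cuts on the vertical lines, Poisson bridges between neighbouring lines, and weight $q$ per cluster. Suppose $1\le q\le4$ and the bridge rate is $q$ times the cut rate. Then the infinite-volume wired measure almost surely has no unbounded cluster.

## 3. The loop model

We use the loop representation of Aizenman and Nachtergaele [13]. The coupling and screening arguments in this section are adapted from standard ones [14].

### 3.1 Definitions

Draw a vertical time *line* for each site. *Column* $c$ lies between lines $c$ and $c+1$. A *bar* at $z=(c,t)$ severs both lines at time $t$, joins the two lower ends, and joins the two upper ends. On the half-line, a bar in column 0 is called a *mark*; it severs line 1 and leaves both ends open. These are the diagrams of $e_c$ and $p_1$, with $|{\uparrow}\rangle$ at each open end.

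A configuration $\eta$ of bars splits the lines into *strands*. Let $\ell(\eta)$ be the number of closed strands. Let $\mathbb P$ be the Poisson process with rate $r_c$ in column $c$, where marks have rate $a$ and other bars have rate 1. For a finite chain with periodic time, the Dyson expansion gives
$$\operatorname{tr}e^{-\beta K}=\text{const}\int2^{\ell(\eta)}\,d\mathbb P(\eta).$$

Let $D$ be a product of vectors $d$ on disjoint pairs of sites and of $|{\uparrow}\rangle$ on the remaining sites. Replacing periodicity by $D$ at both time ends destroys at most $N$ closed strands, where $N$ is the number of sites. Hence $\operatorname{tr}e^{-\beta K}\le2^N\langle D,e^{-\beta K}D\rangle$, and so
$$D\text{ is not orthogonal to the ground space.}\tag{1}$$
This remains true if $K$ also contains $-a'p_N$ with $a'\ge0$.

We need two models:

- the *half-line model*, with mark rate $a\ge0$;
- the *line model*, with rate $u\in[0,1]$ in column 0 and rate 1 elsewhere.

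A *box* $\Lambda$ consists of finitely many consecutive lines, the columns between them, and a compact time interval. A half-line box starts with line 1 and includes column 0. The *outer lines* are the first and last lines, or only the last in a half-line box.

A *boundary condition* $\xi$ severs the outer lines at finitely many points. It then joins in pairs some of the resulting ends and of the ends at the top and bottom. The pairing need not be planar. Let $\mu^\xi_\Lambda$ be the probability measure proportional to $2^{\ell^\xi}\mathbb P$.

In any of our finite loop systems, the conditional law in a box given the bars outside it is some $\mu^\xi_\Lambda$. We call this the *Markov property*.

A *window* is a finite set of columns times a compact time interval. We call a model *mixing* if there is a probability measure $\mu$ on infinite configurations such that:

- **(M1)** on each window, $\mu^\xi_\Lambda\to\mu$ in total variation as $\Lambda$ exhausts space-time, uniformly in $\xi$;
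- **(M2)** $\mu$-almost surely every strand is bounded.

By the Markov property, (M1) holds if for each window and each $\epsilon>0$ there is a box in which any two boundary conditions give $\epsilon$-close laws on the window. The limit $\mu$ then inherits the translation symmetries of the model.

### 3.2 Coupling

Adding a bar $z$ multiplies the weight by $\lambda^\xi(z,\eta)\in\{\frac12,1,2\}$. The measure $\mu^\xi_\Lambda$ is reversible for the following dynamics. Each bar dies at rate 1. Proposals arrive with intensity $2r_c$ and carry a label uniform on $[0,2]$. A proposal is accepted if its label is at most $\lambda^\xi$.

In particular, the bars are dominated by a Poisson process with rates $2r_c$. Bar counts in a window have uniformly bounded second moments, so (M1) also gives convergence of their means.

We couple two such dynamics by using the same proposals, labels and death clocks. The pair returns to the empty state in finite mean time, so it has a unique stationary law. We call this law the *stationary coupling*.

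Now regard each odd column as a vertical segment of a planar graph. A bar in an odd column is a *cut* of that segment. A bar in an even column, other than a mark, is a *bridge* between the neighbouring odd columns. The components of this graph are *clusters*. A mark at time $t$ attaches the point of column 1 at time $t$ to the left wall, and its cluster is called *marked*.

Write $\eta\preceq\eta'$ if $\eta\subset\eta'$ in even columns and $\eta\supset\eta'$ in odd columns. A position $z$ in an even column is *open* if it carries a bar; one in an odd column is open if it does not. Let $\eta^z$ and $\eta_z$ be $\eta$ with $z$ open and closed, and set
$$\Delta^\xi(z,\eta)=\ell^\xi(\eta^z)-\ell^\xi(\eta_z).$$
Thus $\lambda^\xi=2^{\Delta^\xi}$ in even columns and $\lambda^\xi=2^{-\Delta^\xi}$ in odd ones. If $\Delta^\xi(z,\eta)\le\Delta^{\xi'}(z,\eta')$ whenever $\eta\preceq\eta'$, the coupled dynamics preserves the order. The stationary coupling is then ordered.

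Two kinds of box have a distinguished boundary condition.

- A *free box* has odd first line and even last line. The condition $0$ joins the two lines of each odd column, at the top and at the bottom.
- A *wired box* has odd last line, and its first line is even (or is line 1 of a half-line box). The condition $1$ joins the two lines of each even column, at the top and at the bottom; on the half-line it leaves line 1 open. We add to the graph a *frame*, made of the top side, the bottom side and the odd columns just beyond the outer lines. The frame counts as marked.

In both cases the strands trace the boundaries of the clusters. So $\ell=k+f$, where $k$ counts unmarked clusters and $f$ counts independent cycles. For a bridge or cut position this gives
$$\Delta^{0},\Delta^1=\begin{cases}1&\text{if the ends of $z$ are in the same cluster of }\eta_z,\\0&\text{if they are in different marked clusters,}\\-1&\text{otherwise.}\end{cases}$$
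For a mark, the value is $0$ if the cluster is already marked and $-1$ otherwise. Hence $\Delta^0$ and $\Delta^1$ are increasing in $\eta$.

**Lemma 4.** For every $\xi$, the stationary coupling gives $\mu^0_\Lambda\preceq\mu^\xi_\Lambda$ in a free box and $\mu^\xi_\Lambda\preceq\mu^1_\Lambda$ in a wired box. In the line model, $\mu^1_\Lambda$ is stochastically increasing in $u$.

*Proof.* Reconnecting two distinct strands never increases $\ell$, and it lowers $\ell$ by one if either strand is closed. The same is true of severing a strand by a mark.

In a wired box we show $\Delta^\xi\le\Delta^1$. This is clear if $\Delta^1=1$, or if $z$ is a mark and $\Delta^1=0$. Otherwise, in $\eta_z$, one end of $z$ lies in a cluster containing neither the frame nor another end of $z$. If $\Delta^1=-1$, this cluster can be chosen unmarked. The strand bounding it at $z$ is unaffected by $\xi$, and is closed if the cluster is unmarked. Opening $z$ severs this strand or reconnects it with a different one. This gives the inequality.

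In a free box we show $\Delta^\xi\ge\Delta^0$. We may assume $\Delta^0\ge0$. In $\eta^z$, the position $z$ lies on a cycle if $\Delta^0=1$, and on a path from the wall to the wall if $\Delta^0=0$. The strand on the inner side of $z$ is enclosed. It is therefore unaffected by $\xi$ and distinct from the strand on the other side, and it is closed if $\Delta^0=1$. Closing $z$ reconnects these two strands. This gives the inequality.

Finally, increasing $u$ only adds proposals in an even column. ∎

### 3.3 Mixing without a field

**Lemma 5.** The line model is mixing for every $u\in[0,1]$. So is the half-line model with $a=0$.

*Proof.* Euler's formula gives $2^{k+f}=\text{const}\cdot4^k\,2^{\#\text{bridges}-\#\text{cuts}}$. So for $u=1$, $\mu^1_\Lambda$ is the wired measure of (F5) with $q=4$, bridge rate $2$ and cut rate $\frac12$.

Fix a window $W$. By (F5) and Lemma 4, for every $u\le1$,
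$$\lim_{n\to\infty}\limsup_\Lambda\,\sup_\xi\mu^\xi_\Lambda(\text{a cluster touching $W$ reaches distance }n)=0.\tag{2}$$
Let $M$ be the number of bridges in $W$ minus the number of cuts in $W$.

Take a wired box $\Lambda^1$ and a free box $\Lambda^0\supset\Lambda^1$. For $\eta$ with law $\mu^1_{\Lambda^1}$, let $\mathcal C$ be the cluster of the frame. Let $\mathcal R$ be the set of positions in $\Lambda^1$ that do not touch the closure of $\mathcal C$. If we suppress all updates outside $\mathcal R$, the dynamics conserves $\mathcal C$ and remains reversible for $\mu^1_{\Lambda^1}$.

Couple this restricted dynamics with the stationary dynamics $\eta'$ of $\mu^0_{\Lambda^0}$. For $z\in\mathcal R$, we have $\Delta^1(z,\eta)=1$ if the ends of $z$ are joined within $\mathcal R$ in $\eta_z$, and $\Delta^1(z,\eta)=-1$ otherwise. Hence $\Delta^1(z,\eta)\le\Delta^0(z,\eta')$ whenever $\eta\preceq\eta'$ on $\mathcal R$. This order therefore holds from the first time both configurations are empty on $\mathcal R$. Running the dynamics for a long time and using Cauchy–Schwarz, we get
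$$\mu^1_{\Lambda^1}(M)-\mu^0_{\Lambda^0}(M)\le C_W\,\mu^1_{\Lambda^1}(W\not\subset\mathcal R)^{1/2}.$$
By (2), the right side is at most $\epsilon$ for large $\Lambda^1$.

Let $\Lambda\supset\Lambda^0$ be a wired box. Lemma 4 and the Markov property give
$$\mu^0_{\Lambda^0}(M)\le\mu^\xi_\Lambda(M)\le\mu^1_\Lambda(M)\le\mu^1_{\Lambda^1}(M).$$
For an ordered pair of configurations, the difference in $M$ counts the bars in $W$ that belong to only one of them. So $\mu^\xi_\Lambda$ and $\mu^1_\Lambda$ are $\epsilon$-close on $W$. This proves (M1). Property (M2) follows from (2), because each strand follows the boundary of a cluster.

The half-line model with $a=0$ is the right half of the line model with $u=0$, under boundary conditions that do not join the two halves. ∎

## 4. Low energy determines local expectations

**Lemma 6.** Consider the line model with $u=1$, or a half-line model that is mixing. There is a state $\omega_*$ such that, for each local self-adjoint $A$ and each $\epsilon>0$, there are $R,C>0$ with the following property.

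- On the line, if the intervals $[x_j-R,x_j+R]$, $1\le j\le n$, are disjoint and contained in $I$, then
$$\sum_{j=1}^n\big(\theta_{x_j}A-\omega_*(A)\big)\le n\epsilon+C\big(K_I-E(K_I)\big).\tag{3}$$
- On the half-line, for all $N\ge R$,
$$A-\omega_*(A)\le\epsilon+C\big(K^a_N-E(K^a_N)\big).\tag{4}$$

*Proof.* Let $|X|\ge\|X\|$ be the sum of the moduli of the coefficients of $X$ in the basis of Pauli strings. Inserting operators $X_i$ at given times in $\operatorname{tr}e^{-\beta K}$ multiplies the weight of $\eta$ by a factor $F$, which is multilinear in the $X_i$.

For Pauli strings, $F$ is a product over strands. A closed strand contributes $\frac12\operatorname{tr}U$ and an open one $\langle{\uparrow}|U|{\uparrow}\rangle$, where $U$ is a product of Pauli matrices and their transposes. Thus in general
$$|F|\le\prod_i|X_i|.\tag{5}$$

Let $f_A$ be the factor for a single insertion of $A$ at time 0. It depends only on the strands through the insertion. Define $\omega_*(A)=\mu(f_A)$. By (M1) and (M2), $\omega_*$ is the limit of the Gibbs states as the volume and $\beta$ tend to infinity. So it is a state.

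We may assume $\omega_*(A)=0$ and $|A|\le1$. Fix $s\in(0,\frac12]$. Let $G$ be the event that all strands through the insertion stay in a given large window. By mixing, we can choose this window, and then a box $\Lambda$ of radius $R$ containing it in its interior, so that for all $\xi$
$$\mu^\xi_\Lambda(G^c)\le s,\qquad|\mu^\xi_\Lambda(f_A1_G)|\le s .$$
Put $Y=|1+sf_A|$ on $G$ and $Y=1+s$ off $G$. Since $|1+sf_A|\le1+s\operatorname{Re}f_A+s^2/2$, we have
$$\mu^\xi_\Lambda(Y)\le1+3s^2.\tag{6}$$

Let $A_j=\theta_{x_j}A$; on the half-line take $n=1$ and $A_1=A$. Let $\tilde K\ge0$ be the finite Hamiltonian minus its lowest eigenvalue, and let $N$ be the number of sites. Set
$$\tau=3R,\qquad X=\prod_j(1+sA_j)>0,\qquad\mathcal T=e^{-\tau\tilde K/2}Xe^{-\tau\tilde K/2}.$$

The loop expansion of $\operatorname{tr}\mathcal T^k$ has $nk$ insertions, which lie in disjoint translates of $\Lambda$. If $G$ occurs in a translate, that insertion shares no strand with any other. It then factors out of $F$ as a translate of $1+sf_A$. We bound the remaining insertions by (5). Hence $|F|$ is at most the product of the $nk$ translates of $Y$.

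Applying (6) and the Markov property to one box at a time gives
$$\|\mathcal T\|^k\le\operatorname{tr}\mathcal T^k\le(1+3s^2)^{nk}\operatorname{tr}e^{-k\tau\tilde K}\le2^N(1+3s^2)^{nk}.$$
Letting $k\to\infty$ yields $X\le e^{3ns^2}e^{\tau\tilde K}$. The logarithm is operator monotone, and $\log(1+sA_j)\ge sA_j-s^2$. Therefore
$$\sum_jA_j\le4ns+(\tau/s)\tilde K .$$
Take $s\le\epsilon/4$. ∎

Write $\omega_{\mathbb Z}$ for the state $\omega_*$ on the line. Applying (3) to $\pm A$ shows that ground states of $K_{[-L,L]}$ converge to $\omega_{\mathbb Z}$.

**Corollary 7.** Let $\omega$ be any ground state on the line, or on the half-line with any field. For local $A$ and $B$,
$$\omega(A\,\theta_xB)\to\omega(A)\,\omega_{\mathbb Z}(B)\qquad(|x|\to\infty).$$

*Proof.* By linearity, assume $0\le A\le1$, $B=B^*$ and $\omega_{\mathbb Z}(B)=0$. Let $I$ be a finite interval avoiding site 1 and the support of $A$.

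Let $\phi$ be a ground vector of $K_I$, and put $X_i=|\phi\rangle\langle i|$, where $i$ runs over an orthonormal basis on $I$. Sum the inequalities $\omega(X_i^*[K,X_i])\ge0$. The two bonds leaving $I$ contribute at most 4, so $\omega(K_I-E(K_I))\le4$.

Multiply (3), written for $B$, by the commuting positive operator $A$. This gives
$$\sum_{j=1}^n\omega(A\,\theta_{x_j}B)\le n\epsilon+4C$$
for any well separated, distant points $x_j$ on one side of the origin. So $\omega(A\,\theta_xB)>2\epsilon$ for only finitely many $x$. The same applies to $-B$. ∎

## 5. Exchanging two copies of the chain

Take two copies of the chain, with total Hamiltonian $\mathbb K=K^{(1)}+K^{(2)}$. We use the swap operator familiar from replica computations of Rényi entropies.

Let $V_\parallel=e_0^{(1)}+e_0^{(2)}$. Let $V_\times$ be the analogous sum in which site 0 of each copy is coupled to site 1 of the other copy. Put $V=V_\parallel-V_\times$. Swapping the copies at all sites on one side of this bond turns $\mathbb K$ into $\mathbb K+V$.

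Let $\mathbb K_L$ be the doubled Hamiltonian on $[-L,L]$, shifted so that its lowest eigenvalue is 0. Define
$$\Gamma(t)=\lim_{L\to\infty}e^{it(\mathbb K_L+V)}e^{-it\mathbb K_L}.$$
This is the solution of $\Gamma'=i\Gamma\alpha_t(V)$ with $\Gamma(0)=1$. By (F1), the limit exists in norm, locally uniformly in $t$.

**Lemma 8.** There is a probability measure $\nu$ on $[0,\infty)$, with $0$ in its support, such that
$$(\omega_{\mathbb Z}\otimes\omega_{\mathbb Z})\big(\Gamma(s)^*\Gamma(t)\big)=\int e^{i(t-s)E}\,d\nu(E).$$

*Proof.* Let $\rho_L$ be the normalized projection onto $\ker\mathbb K_L$. Let $\nu_L$ be the spectral measure of $\mathbb K_L+V$ in the state $\rho_L$. It is supported on $[0,\infty)$, because $\mathbb K_L+V$ is unitarily equivalent to $\mathbb K_L$. We have $\rho_L\to\omega_{\mathbb Z}\otimes\omega_{\mathbb Z}$. By Lévy's continuity theorem, $\nu_L$ converges weakly to a measure $\nu$ satisfying the formula.

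For $\bullet\in\{\parallel,\times\}$, $u\in[0,1]$ and $\beta\ge T$, put
$$Z_\bullet(u)=\operatorname{tr}\Big[e^{-(\beta-T)\mathbb K_L}\,e^{-T(\mathbb K_L+V_\parallel-uV_\bullet)}\Big].$$
Then
$$Z_\times(0)=Z_\parallel(0),\qquad\lim_{\beta\to\infty}\frac{Z_\times(1)}{Z_\parallel(1)}=\int e^{-TE}\,d\nu_L(E).\tag{7}$$

Each $Z_\bullet(u)$ is the partition function of a loop system. During $[0,T]$ its two central columns have rate $u$, and are attached either straight or crossed. The quantity $u\,\partial_u\log Z_\bullet$ is the expected number of bars in these two columns during $[0,T]$. It lies in $[0,4uT]$.

Fix $u>0$ and $\epsilon>0$. Consider a unit time interval in a central column, at distance more than $R$ from the times $0$ and $T$. In either geometry, it is the centre of a box of radius $R$ of the line model with parameter $u$. The geometry affects only the boundary condition of this box. By Lemma 5, for $R=R(u,\epsilon)$ the two expected bar counts in the interval differ by at most $\epsilon$. Summing over unit intervals gives
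$$\sup_{L,\beta\ge T}\frac1T\Big|\partial_u\log\frac{Z_\times(u)}{Z_\parallel(u)}\Big|\to0\qquad(T\to\infty).$$

The left side is at most 4. Integrate over $u\in[0,1]$ by dominated convergence, and use (7). We obtain $\int e^{-TE}d\nu(E)=e^{-o(T)}$. Hence $0\in\operatorname{supp}\nu$. ∎

**Proposition 9.** On the line let $K_n=K_{[-n,n]}$. On the half-line let $K_n=K^a_{N_n}+b_n\cdot\vec\sigma_{N_n}$, where $N_n\to\infty$ and the $b_n\in\mathbb R^3$ are arbitrary. For every ground state $\omega$ of the corresponding infinite chain and every local self-adjoint $A$,
$$\limsup_{n\to\infty}\big[E(K_n+A)-E(K_n)\big]\le\omega(A).\tag{8}$$

*Proof.* Pass to a subsequence that attains the limsup and along which ground states $\psi_n$ of $K_n$ converge to a ground state $\omega'$. Work in the GNS representation of $\omega\otimes\omega'$, with cyclic vector $\Psi$. Its Hamiltonian is $\mathsf K=\mathsf K_1+\mathsf K_2$, where $\mathsf K_1,\mathsf K_2\ge0$.

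Let $S$ be the local unitary that swaps the two copies on an interval $J$ containing the support of $A$. On the half-line take $J=[1,x]$ and let $x\to\infty$. On the line take $J=[y+1,x]$, and let first $x\to\infty$ and then $y\to-\infty$. Let $k\in\{1,2\}$ be the number of bonds of the chain that leave $J$.

The difference $S\mathbb KS-\mathbb K$ equals $\theta_xV$ if $k=1$, and $\theta_xV+\theta_yV$ if $k=2$. Thus $\alpha_t(S)=S\Gamma_J(t)$, where $\Gamma_J$ is defined like $\Gamma$, with this perturbation. By (F1), $\Gamma_J(t)$ differs by $o(1)$ in norm from $\theta_x\Gamma(t)$ if $k=1$, and from $\theta_x\Gamma(t)\,\theta_y\Gamma(t)$ if $k=2$.

Approximate $\Gamma(s)$ and $\Gamma(t)$ by local operators, and apply Corollary 7 to $\omega$ and $\omega'$. With Lemma 8 this gives
$$\langle e^{is\mathsf K}S\Psi,A^{(2)}e^{it\mathsf K}S\Psi\rangle=(\omega\otimes\omega')\big(\Gamma_J(s)^*A^{(1)}\Gamma_J(t)\big)\to\omega(A)\int e^{i(t-s)E}\,d\nu^{*k}(E).$$

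Fix $\epsilon>0$ and a real $g\in C_c^\infty(-\epsilon,\epsilon)$ with $g(0)=1$. Put $\Phi_J=g(\mathsf K)S\Psi$. Fourier inversion and dominated convergence give
$$\langle\Phi_J,A^{(2)}\Phi_J\rangle\to\kappa\,\omega(A),\qquad\|\Phi_J\|^2\to\kappa,\qquad\kappa=\int g^2\,d\nu^{*k}.$$
Here $\kappa>0$, because $0\in\operatorname{supp}\nu$. So for suitable $J$ the unit vector $\Phi=\Phi_J/\|\Phi_J\|$ satisfies
$$\langle\Phi,(\mathsf K+A^{(2)})\Phi\rangle<\omega(A)+2\epsilon .$$
By (F2), the same holds for a unit vector $X\Psi$ with $X$ local. Since $\mathsf K_2\le\mathsf K$, it follows that
$$(\omega\otimes\omega')\big(X^*[K^{(2)},X]+X^*A^{(2)}X\big)<\omega(A)+2\epsilon .$$

Define a positive functional on the $n$-th finite chain by $\varphi_n(B)=(\omega\otimes\psi_n)(X^*B^{(2)}X)$. Then $\varphi_n(1)\to1$. Since $\psi_n$ is supported on the ground space of $K_n$, for large $n$ we have
$$\varphi_n\big(K_n-E(K_n)+A\big)=(\omega\otimes\psi_n)\big(X^*[K^{(2)},X]+X^*A^{(2)}X\big)<\omega(A)+2\epsilon .$$
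The variational principle now gives (8), since $\epsilon$ is arbitrary. ∎

**Corollary 10.** The chain on $\mathbb Z$ has a unique ground state. So does the half-infinite chain whenever its loop model is mixing. In both cases the ground state is $\omega_*$.

*Proof.* Take $b_n=0$ on the half-line. Lemma 6, applied to a single copy of $-A$, gives for large $n$
$$E(K_n+A/C)-E(K_n)\ge(\omega_*(A)-\epsilon)/C .$$
By (8), every ground state $\omega$ satisfies $\omega(A)\ge\omega_*(A)-\epsilon$. Let $\epsilon\to0$, and then replace $A$ by $-A$. ∎

It remains to prove mixing for $a>0$. Marks favour connections, so comparison with (F5) no longer applies. We first determine the boundary magnetization.

## 6. The boundary energy

In this section we use the original spin basis.

**Lemma 11.** For even $N$ and every $z>1$,
$$E_N\Big(-\frac{\mathbf e}z,\frac{\mathbf e}{z-1}\Big)=E_N(0,0)-\frac1{z(z-1)} .$$

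*Proof.* We use the oscillator Lax matrix from the construction of Baxter's $Q$-operator [15]:
$$L=\begin{pmatrix}z+y\partial_y&y\\\partial_y&1\end{pmatrix}.$$
Its entries act on $\mathbb C[y]$. Write $L_x$ for this matrix acting on spin $x$. For an operator $X$ on $\mathbb C[y]$, put $\langle X\rangle=(X1)|_{y=0}$, and apply this entrywise. Set
$$M=L_1\cdots L_N,\qquad M'=L_1\cdots L_{N-1},\qquad O=\langle M\rangle .$$

A direct check gives $[L_{kj},L_{il}]=p_{ij}L_{kl}-L_{ij}p_{kl}$. For the transposition $P_{12}=(1+\vec\sigma_1\cdot\vec\sigma_2)/2$, this says $[P_{12},L_1L_2]=p_1L_2-L_1p_2$. The sum over bonds telescopes, as in Sutherland's classical argument. With $H_0=H_N(0,0)$ we get
$$\tfrac12[H_0,O]=\langle p_1L_2\cdots L_N\rangle-\langle M'\rangle p_N .\tag{9}$$
Evaluation at $y=0$ turns the first row of $L_1$ into $(z,0)$. So the first term on the right is $p_1O/z$.

Let $v$ be the singlet ground vector of $H_0$. Decompose it at the last site as $v=v_1\otimes|{\uparrow}\rangle+v_2\otimes|{\downarrow}\rangle$. Since $[L,y]=L\sigma^-$, we have $[M,y]=M\sum_x\sigma^-_x$. Hence $\langle My\rangle v=0$. The $\downarrow$ component of this identity at site $N$ is
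$$\langle M'\rangle v_1+\langle M'y\rangle v_2=0.$$
It follows that
$$p_NOv=\big(z\langle M'\rangle v_1+\langle M'y\rangle v_2\big)\otimes|{\uparrow}\rangle=(z-1)\langle M'\rangle p_Nv .$$
Substituting in (9) and using $2p=1+\sigma^z$, we obtain
$$\Big(H_0-\frac{\sigma^z_1}z+\frac{\sigma^z_N}{z-1}\Big)Ov=\Big(E_N(0,0)-\frac1{z(z-1)}\Big)Ov .\tag{10}$$

Counting degrees in $y$ shows that $O$ conserves the total $S^z$. In the sector $S^z=0$, its diagonal entries equal $z^{N/2}$ and its other entries have lower degree in $z$. So $Ov\ne0$ for large $z$.

By Perron–Frobenius, the lowest eigenvalue in this sector is simple for all real longitudinal fields. It is therefore analytic in $z>1$. For large $z$ it is the only eigenvalue near $E_N(0,0)$, so it is the eigenvalue in (10). By analyticity, the two agree for all $z>1$.

Finally, $N$ is even, so in the basis of Section 2 the two boundary terms are negative multiples of $p_1$ and $p_N$, up to constants. By (1), a product of singlets overlaps the ground space. Hence the sector $S^z=0$ contains a ground state. ∎

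**Lemma 12.** The energy formula of Theorem 3 holds. For $a>0$, every half-line ground state with field $a\mathbf e$ satisfies $\omega(\sigma^z_1)=\mathcal E'(a)$.

*Proof.* Take any $N_n\to\infty$ and any $b_n\in\mathbb R^3$. The functions
$$a\mapsto E_{N_n}(a\mathbf e,b_n)-E_{N_n}(0,b_n)$$
are concave and 1-Lipschitz on $\mathbb R$, and vanish at 0. Let $f$ be a subsequential limit. By Proposition 9, every half-line ground state $\omega$ with field $a\mathbf e$ satisfies
$$f(a')-f(a)\le(a'-a)\,\omega(\sigma^z_1)\qquad\text{for all }a'\in\mathbb R.\tag{11}$$

Ground states exist for every $a$. So any two such limits have the same derivative almost everywhere, and hence are equal. Thus there is a single limit $f$, independent of $N_n$ and $b_n$.

By rotation and reflection symmetry,
$$E_N(h,b)-E_N(0,b)\to f(|h|),\qquad E_N(0,b)-E_N(0,0)\to f(|b|).$$
Adding these and using Lemma 11, we find for $\zeta>0$
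$$f\Big(\frac1\zeta\Big)+f\Big(\frac1{\zeta+1}\Big)=-\frac1{\zeta(\zeta+1)}.$$
The function $\mathcal E$ satisfies the same equation, because $(1+e^{-t})\tanh(t/2)=1-e^{-t}$. So $(f-\mathcal E)(1/\zeta)$ changes sign under $\zeta\mapsto\zeta+1$. It also tends to 0 as $\zeta\to\infty$, and therefore vanishes.

Since $\mathcal E$ is differentiable, (11) gives $\omega(\sigma^z_1)=\mathcal E'(a)$. ∎

## 7. Mixing at a boundary with a field

**Lemma 13.** The half-line model is mixing for every $a>0$.

*Proof.* For a wired box $\Lambda$, let $(\eta,\eta')$ be the stationary coupling of $\mu^\xi_\Lambda$ and $\mu^1_\Lambda$. For a compact time interval $J$, set
$$q_c(J)=\limsup_\Lambda\,\sup_\xi\operatorname{Prob}\big(\eta\ne\eta'\text{ on }\{c\}\times J\big).$$
To prove (M1), we show by induction on $c$ that $q_c(J)=0$ for all $J$.

**Step 1: the marks agree.** By Lemma 12, $\omega(p_1)$ takes the same value $m$ in every ground state.

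Consider a free or wired box with $N$ lines and time interval $[-T,T]$. Under its distinguished boundary condition, the partition function is proportional to $\langle D,e^{-2TK^a_N}D\rangle$. Here $D=d^{\otimes N/2}$ in the free case and $D=|{\uparrow}\rangle\otimes d^{\otimes(N-1)/2}$ in the wired case. The expected number of marks in $J$ is
$$a\int_J\frac{\langle D,e^{-(T-t)K^a_N}\,p_1\,e^{-(T+t)K^a_N}D\rangle}{\langle D,e^{-2TK^a_N}D\rangle}\,dt .$$
By (1), as $T\to\infty$ this tends to $a|J|\psi_N(p_1)$ for some ground state $\psi_N$ of $K_N^a$. By (F3), that tends to $a|J|m$ as $N\to\infty$.

So there are a free box and a wired box whose expected counts are both within $\epsilon$ of $a|J|m$. By Lemma 4 and the Markov property, the same is true in every box containing both, with any boundary condition. The coupling is ordered, so $q_0(J)=0$.

**Step 2: a disagreement propagates towards the wall.** Let $c\ge1$ and $0<\delta<1$. Suppose a bar $(c,t)$ with $t\in J$ belongs to exactly one of $\eta,\eta'$. By Poisson domination, outside an event of probability $C\delta$, neither configuration has any other bar in columns $c-2,\dots,c+1$ within time $3\delta$ of $t$. The constant $C$ does not depend on $\delta$, $\Lambda$ or $\xi$.

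Run the coupled dynamics for one unit of time. With probability at least some $\gamma(\delta)>0$, independent of $\Lambda$ and $\xi$, no bar in this neighbourhood dies and it receives exactly three proposals, in the following order:

1. one in $\{c-1\}\times(t-\delta,t)$, with label below $\frac12$;
2. one in $\{c\}\times(t+\delta,t+2\delta)$, with label below $\frac12$;
3. one in $\{c-1\}\times(t,t+\delta)$, with label in $(\frac12,1)$.

Both configurations accept the first two proposals.

In the configuration that contains $(c,t)$, the two bars in column $c$ now bound a small closed strand. The third bar would merge it with another strand, or sever it if $c=1$. So $\lambda=\frac12$, and the proposal is rejected.

In the other configuration, the third bar lies directly above the first, with nothing in between. Since $e^2=2e$ and $p^2=p$, we have $\lambda\ge1$, and the proposal is accepted.

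The two configurations now differ in column $c-1$. By stationarity,
$$q_{c-1}(J+[0,1])\ge\gamma(\delta)\big(q_c(J)-C\delta\big).$$
The left side vanishes by induction, and $\delta$ is arbitrary. So $q_c(J)=0$, which proves (M1).

**Step 3: strands are bounded.** The limit $\mu$ is invariant under time translations. Let $w_c$ be the expected number, per unit time, of bars in column $c$ that lie on an unbounded strand.

For large even $L$, column $L$ is the centre of a large box of the line model with $u=1$. So Lemma 5, the Markov property and the second-moment bound give $w_L\to0$ along even $L$.

An unbounded strand has at most one open end. Consider the unbounded strands that start at marks during $[0,T]$. Each leaves the rectangle with lines $1,\dots,L$ and times $[0,T]$. At most $2L$ of them leave through the top or bottom. The others leave through bars in column $L$, with at most two per bar. Hence
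$$w_0T\le2L+2w_LT .$$
Letting $T\to\infty$ and then $L\to\infty$ gives $w_0=0$.

Since $\lambda\ge\frac12$, every measurable $G\ge0$ satisfies
$$\mu\Big[\sum_{(c,t)\in\eta}G(t,\eta)\Big]\ge\frac{r_c}2\int\mu\big[G(t,\eta\cup\{(c,t)\})\big]\,dt .$$
In a box this follows from the Mecke formula for the Poisson process. It passes to $\mu$ for bounded local $G$ by (M1), and then to all $G$ by a monotone class argument.

If the point of line $c+1$ at time $t$ is on an unbounded strand, then a bar added at $(c,t)$ lies on an unbounded strand. So $w_c=0$ implies that almost surely no unbounded strand meets line $c+1$. This in turn gives $w_{c+1}=0$. Induction proves (M2). ∎

## 8. Proofs of the theorems

Theorem 2 follows from Corollary 10 together with Lemmas 5 and 13.

For Theorem 1, every weak limit point of $\psi_N$ is a half-line ground state by (F3). So it equals $\omega_h$. The time-dependent statement follows from (F1).

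For Theorem 3, use Lemma 12 and $\mathcal E'(a)=-\int_0^\infty se^{-s}\tanh(as/2)\,ds$. By uniqueness, $\omega_h$ is invariant under rotations about $h$, so the transverse components of $\omega_h(\vec\sigma_1)$ vanish. ∎

## 9. Complex fields

Let $h_3,b_3$ be real and nonzero, and let $c_\pm\in\mathbb C$ satisfy $c_+c_-\ge0$. Consider
$$\bar H_N=H_N(h_3\mathbf e,b_3\mathbf e)+c_+\sigma^+_N+c_-\sigma^-_N .$$
The case $c_-=0$ is the Hamiltonian of [1, Theorem 6.1].

**Proposition 14.** The spectrum of $\bar H_N$ is real. Let $\Pi_N$ be the Riesz projection of its lowest eigenvalue. For every local $A$,
$$\operatorname{tr}(A\Pi_N)/\operatorname{tr}\Pi_N\to\omega_{h_3\mathbf e}(A).$$
The limit is along all $N$ if $c_+c_->0$, and along those $N$ with $(-1)^Nh_3b_3<0$ if $c_+c_-=0$.

*Proof.* Suppose $c_+c_->0$. A rotation about $\mathbf e$ through a fixed complex angle makes $\bar H_N$ self-adjoint. The state $\omega_{h_3\mathbf e}$ is invariant under real rotations about $\mathbf e$, and hence, on local operators, under complex ones. So Theorem 1 applies.

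Suppose $c_+c_-=0$. The perturbation is strictly triangular with respect to $S^z$, so it does not change the spectrum. Under the parity condition, in the basis of Section 2 the right boundary term is a constant minus $2|b_3|P$. Here $P=|{\uparrow}\rangle\langle v|$ or $P=|v\rangle\langle{\uparrow}|$, with $\langle v|{\uparrow}\rangle=1$. Represent $P$ by marks on line $N$.

Orient odd lines upwards and even lines downwards. Bars respect this orientation. The ends carrying $v$ are then either all initial or all terminal, so each open strand has at most one of them and has weight 1. The loop measure is therefore the same positive measure as for $c_\pm=0$.

If $A$ is supported on $m$ sites, its insertion factor is bounded by $\|v\|^m|A|$. It equals $f_A$ unless a strand through the insertion reaches line $N$. By Lemma 13,
$$\frac{\operatorname{tr}(Ae^{-\beta\bar H_N})}{\operatorname{tr}e^{-\beta\bar H_N}}\to\omega_{h_3\mathbf e}(A)$$
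as $N,\beta\to\infty$ in any manner.

For fixed $N$, this ratio is bounded in $\beta$ for every $A$. So the lowest eigenvalue has no nontrivial Jordan block, and the limit of the ratio as $\beta\to\infty$ is $\operatorname{tr}(A\Pi_N)/\operatorname{tr}\Pi_N$. ∎
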